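\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=26mm]{geometry}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{df}{Definition}[section]
\newtheorem{lem}[df]{Lemma}
\newtheorem{prop}[df]{Proposition}
\newtheorem{rmk}[df]{Remark}
\newtheorem{thm}[df]{Theorem}
\def\R{\mathbb{R}}
\def\e{\mathbf{e}}
\def\C{\mathcal{C}}
\def\F{\mathcal{F}}
\def\G{\mathcal{G}}
\def\HH{\mathcal{H}}
\def\X{\mathcal{X}}
\def\eps{\varepsilon}

\begin{document}
\title{\bf Attainability of steady fall and large time trajectories of several rigid balls in a Navier-Stokes fluid}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\bf Abstract.} Finitely many rigid balls sink under weak gravity through a Navier-Stokes fluid filling the rest of $\R^3$. Suppose that they start far apart in an admissible configuration. We prove, for every weak solution, that they never collide and that each of them attains its terminal velocity. Balls with a common terminal velocity drift apart like $t^{1/3}$, and their rescaled positions tend to a central configuration of celestial mechanics. If the terminal velocities are all different, each ball is advanced by an explicit multiple of $\log t$ by the wakes of the faster ones.

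\section{Introduction}

Let $N\ge2$ rigid balls be released in an unbounded viscous incompressible fluid and sink under their own weight. We ask whether each ball attains the steady fall that it would have on its own, and how the balls move relative to one another as $t\to\infty$. Theorem \ref{main} answers both questions for weak gravity and well separated initial positions.

The attainability of steady flows goes back to the starting problem of Finn \cite{Fi1}. For one body with a small prescribed translation, it was solved by Galdi, Heywood and Shibata \cite{GHS}, and Hishida and Maremonti \cite{HM} allowed large initial disturbances. For a body that moves freely, steady falls exist (Serre \cite{Se}), but much less is known about the dynamics. The return to rest of one body without persistent forcing was studied by Ervedoza, Maity and Tucsnak \cite{EMT}, Galdi \cite{Ga2}, and Galdi and Maremonti \cite{GM}. Hishida \cite{Hi} proved the stability of small motions of one ball, such as self-propelled ones. In \cite{Ga2}, the large time behavior under a constant force, and in free fall in particular, is singled out as an open question. For several bodies, Bravin, Feireisl, Roy and Zarnescu \cite{BFRZ} treated a bounded container, in which the motion dies out.

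In the physical literature, the interaction of distant falling spheres has been modelled since Oseen \cite{Os} by letting each sphere drift in the steady flows of the others. From such a model Subramanian and Koch \cite{SK} predicted that a cluster expands like $t^{1/3}$, and this exponent was later observed in experiments \cite{DESK}. To our knowledge, neither the validity of the model for large times nor this prediction has been derived from the Navier-Stokes equations.

We turn to the equations. The density and the viscosity of the fluid are equal to $1$, and gravity is $g\e$ with $g>0$ and $|\e|=1$. The ball $B_i(t)$ has center $h_i(t)$, radius $r_i$, angular velocity $\omega_i(t)$ and constant density $\rho_i>1$. Its excess mass is $m_i=(\rho_i-1)|B_i|$ and its effective weight is $F_i=m_ig$. After the hydrostatic pressure is subtracted, the motion obeys
\begin{align}\label{NS}
\left\{
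\begin{aligned}
&\partial_tu+u\cdot\nabla u=\Delta u-\nabla p,\quad \nabla\cdot u=0
&&\text{outside the balls},\\
&u=\dot h_i+\omega_i\times(x-h_i)&&\text{on }\partial B_i(t),\\
&\rho_i|B_i|\,\ddot h_i=F_i\e+\int_{\partial B_i(t)}\mathbb T\mathbf n\,dS,\\
&\tfrac25\rho_i|B_i|r_i^2\,\dot\omega_i=\int_{\partial B_i(t)}(x-h_i)\times\mathbb T\mathbf n\,dS,
\end{aligned}\right.
\end{align}
with $u\to0$ at infinity. Here $\mathbb T=\nabla u+(\nabla u)^\top-pI$, and the normal $\mathbf n$ points into the fluid. The steady fall of a single ball $B$ with velocity $V=\lambda\e$ is described by
\begin{align}\label{sta}
-\Delta W+(W-V)\cdot\nabla W+\nabla P=0,\quad\nabla\cdot W=0\quad\text{in }\R^3\setminus\overline B,
\qquad W=V\quad\text{on }\overline B,
\end{align}
with $W\to0$ at infinity and with drag equal to the effective weight. For small $g$, each ball has such a fall $(W_i,V_i)$, $V_i=\lambda_i\e$; see Proposition \ref{finn}. Far away, $W_i$ consists of a paraboloidal wake, in which it has size $1/|x|$, and of the source flow $\kappa_ix/|x|^3$ elsewhere, where
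\begin{align}\label{kappa}
\kappa_i=\frac{F_i}{4\pi\lambda_i}.
\end{align}
Our aim is to prove Oseen's law
\begin{align}\label{oseenlaw}
\dot h_i\approx V_i+\sum_{j\ne i}W_j(h_i-h_j)
\end{align}
for all time, with an error small enough to determine the trajectories.

There are two main difficulties. First, no change of frame makes the fluid domain independent of time, so the semigroups used for one body are not available. We compare $u$ with $\sum_iW_i(x-h_i(t))$ by an energy argument. This produces the term $(\dot h_i-V_i)\cdot\nabla W_i$, which the dissipation cannot absorb because $W_i\notin L^2$. We therefore let the far wakes evolve by the heat semigroup along the actual trajectories. The resulting correction is small in weak $L^3$ whatever the trajectories are, by an endpoint estimate of the type used by Yamazaki \cite{Ya}. For this reason no smallness of the initial energy is needed. An auxiliary flow in the whole space was also used in \cite{HM} to remove a part with infinite energy.

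Second, the energy argument only gives $\dot h_i-V_i\in L^2(0,\infty)$. This locates $h_i$ up to $o(t^{1/2})$, which is too coarse to detect the interaction. To go further, we test the equations with a steady solution of the adjoint of the linearized free fall problem, in the spirit of the reciprocal theorem (see Lovalenti and Brady \cite{LB}). The terms that are linear in the perturbation then reduce, to leading order, to the difference of the two sides of \eqref{oseenlaw}. The general plan of combining an energy estimate with equations for the positions is familiar from the theory of multi-solitons \cite{MMT}.

Section 2 contains the notation and the statements. Section 3 collects estimates for the steady fall and its adjoint. The theorems are proved in Section 4.

\section{Main theorems}

\subsection{Notation}

Unless stated otherwise, function spaces and spatial integrals are over $\R^3$. We write $\|\cdot\|_p$ and $\|\cdot\|_{3,\infty}$ for the norms of $L^p$ and weak $L^3$, and $\|f\|_{\mathcal M}$ for the total variation of a measure. The subscript $\sigma$ indicates solenoidal fields, and $\mathbb P$ is the Helmholtz projection. We set $\X=\{\varphi\in L^{7/2}_\sigma\mid\nabla\varphi\in L^2\}$, in which $C^\infty_{0,\sigma}$ is dense. A field is called rigid on a set if it has the form $a+a'\times x$ there. The ball with center $h_i(t)$ and radius $2r_i$ is denoted by $B_i^*(t)$.

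Let $x'=x-(x\cdot\e)\e$ be the horizontal part of $x$. We measure distances by
\[
[x]=1+|x'|+|x\cdot\e|^{1/2},\qquad \delta(t)=\min_{i\ne j}\,[h_i(t)-h_j(t)].
\]
Note that $[x+y]\le[x]+[y]$, that $|x|\le[x]^2$, and that $\{[x]\le R\}$ has measure at most $CR^4$. Constants $C$ depend only on $N$, the radii and the densities. Constants $C_g$ may also depend on $g$.

We extend $u$ into the balls by their rigid velocities and put $\rho=1+\sum_i(\rho_i-1)1_{B_i(t)}$. A \emph{test field} on $[0,T]$ is a solenoidal field
\[
\varphi\in W^{1,\infty}(0,T;L^2)\cap L^\infty(0,T;H^1\cap W^{1,\infty})
\]
which is rigid on each $B_i(t)$. Let $u_0\in L^2_\sigma$ be rigid on each $B_i(0)$. A \emph{weak solution} of \eqref{NS} on $[0,T_*)$ consists of locally Lipschitz paths $h_i$, along which the closed balls are disjoint, and of a field
\[
u\in C_w([0,T_*);L^2_\sigma)\cap L^2_{\rm loc}([0,T_*);H^1)
\]
with $u(0)=u_0$ and $u=\dot h_i+\omega_i\times(x-h_i)$ on $B_i(t)$, such that
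\begin{align}
\Big[\int\rho u\cdot\varphi\Big]_s^t
&=\int_s^t\Big\{\int\big(\rho u\cdot(\partial_\tau\varphi+u\cdot\nabla\varphi)-\nabla u:\nabla\varphi\big)+\sum_iF_i\e\cdot\varphi(h_i)\Big\}d\tau,\label{weak}\\
\Big[\frac12\int\rho|u|^2\Big]_0^t
&\le\int_0^t\Big\{-\|\nabla u\|_2^2+\sum_iF_i\e\cdot\dot h_i\Big\}d\tau\label{energy}
\end{align}
for $0\le s\le t<T_*$ and all test fields. We always follow a solution up to the first collision: either $T_*=\infty$, or the least distance between the balls has lower limit $0$ as $t\to T_*$.

This is the usual class. See Feireisl \cite{Fe} for the existence theory and \cite[Section 2.1]{FRZ} for the formulation in arbitrary domains. One often takes only compactly supported $C^1$ test fields that are rigid in a neighborhood of the balls. Before the first collision this gives the same notion, as one sees by dilating the non-rigid part of $\varphi$ slightly about each $h_i(t)$, mollifying and truncating. Uniqueness is not known, and our theorems are assertions about every weak solution.

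\subsection{Main theorems}

Write $i\sim j$ if $i\ne j$ and $\lambda_i=\lambda_j$. For $\zeta\in(\R^3)^N$, set
\[
\G_i(\zeta)=\sum_{j\sim i}\kappa_j\frac{\zeta_i-\zeta_j}{|\zeta_i-\zeta_j|^3},\qquad
\HH(\zeta)=\frac12\sum_i\kappa_i|\zeta_i|^2+\sum_{i<j,\ i\sim j}\frac{\kappa_i\kappa_j}{|\zeta_i-\zeta_j|}.
\]
In self-similar variables, \eqref{oseenlaw} leads to
\begin{align}\label{flow}
\frac{d\zeta}{d\sigma}=-\zeta+\G(\zeta).
\end{align}
This is the gradient flow of $\HH$ for the metric $\sum_i\kappa_i|\zeta_i|^2$. At a critical point, the balls of each common terminal velocity form a central configuration of the Newtonian many-body problem with masses $\kappa_i$.

\begin{df}\label{adm}
A configuration $\xi\in(\R^3)^N$ of distinct points is \emph{admissible} if the following hold.
\begin{enumerate}
\item[(a)] If $\lambda_i\ne\lambda_j$, then $\xi_i+tV_i\ne\xi_j+tV_j$ for all $t\ge0$.
\item[(b)] The solution of \eqref{flow} starting from $\xi$ converges to a local minimizer $\xi^*$ of $\HH$.
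\item[(c)] If $i\sim j$, then $(\zeta_i-\zeta_j)'\ne0$ on the closure of this orbit.
\end{enumerate}
\end{df}

\begin{thm}\label{main}
There is $g_0>0$, depending only on $N$, the radii and the densities, with the following property. Let $0<g\le g_0$, let $\xi$ be admissible and let $M>0$. Then there is $L_0$ such that, whenever
\[
L\ge L_0,\qquad|L^{-1}h(0)-\xi|\le L_0^{-1},\qquad\|u_0\|_2\le M,
\]
every weak solution of \eqref{NS} satisfies the following.
\begin{enumerate}
\item[(i)] (Attainability) $T_*=\infty$, $\dot h_i(t)\to V_i$ and $\omega_i(t)\to0$ as $t\to\infty$, and
\[
\int_0^\infty\Big\|u(t)-\sum_iW_i(\cdot-h_i(t))\Big\|_6^2\,dt<\infty.
\]
\item[(ii)] (Expansion) There is a local minimizer $\xi^\infty$ of $\HH$ with $\HH(\xi^\infty)=\HH(\xi^*)$ such that
\[
h_i(t)=tV_i+(3t)^{1/3}\xi_i^\infty+o(t^{1/3}).
\]
\item[(iii)] (Logarithmic shift) If the $\lambda_i$ are all different, then
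\[
h_i(t)=tV_i+\mu_i(\log t)\,\e+o(\log t),\qquad
\mu_i=\sum_{j:\ \lambda_j>\lambda_i}\frac{F_j}{4\pi(\lambda_j-\lambda_i)}.
\]
\end{enumerate}
\end{thm}

\begin{rmk}
Release from rest is the case $u_0=0$. Admissible configurations exist for every collection of balls: take a global minimizer of $\HH$, rotate each group of equal terminal velocity so that none of its pairs is vertical, and translate the groups horizontally away from one another. If the $\lambda_i$ are all different, (b) and (c) are automatic, and (a) excludes only a faster ball placed exactly above a slower one. Condition (c) keeps balls of equal terminal velocity out of each other's wakes. We do not treat that situation, in which attraction is expected.
\end{rmk}

For a small number of identical balls, the result becomes explicit.

\begin{thm}\label{simplex}
Let $N\in\{2,3,4\}$, let the balls be identical, and write $\kappa=\kappa_i$. Then almost every $\xi\in(\R^3)^N$ is admissible and is such that the solutions in Theorem \ref{main} satisfy
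\[
|h_i(t)-h_j(t)|=(3N\kappa t)^{1/3}(1+o(1))\qquad(i\ne j).
\]
\end{thm}

Thus three balls form an expanding equilateral triangle and four balls a regular tetrahedron. For balls of radius $r$, we have $\kappa\to3r/2$ as $g\to0$. We do not claim that almost every configuration is admissible when $N\ge5$.

Both theorems rest on the following quantitative form of \eqref{oseenlaw}. We write $b_i=\dot h_i-V_i$ and $b=(b_1,\dots,b_N)$.

\begin{thm}\label{law}
Let $0<g\le g_0$ and $M>0$. There are $\delta_*=\delta_*(g)$ and $C_*=C_*(g,M)$ with the following property. Suppose that a weak solution satisfies, for some $T<T_*$,
\begin{align}\label{hyp}
\|u_0\|_2\le M,\qquad\inf_{[0,T]}\delta\ge\delta_*,\qquad\int_0^T\delta^{-7/2}dt\le1.
\end{align}
Then
\begin{align}\label{L2}
\int_0^T\Big(|b|^2+\Big\|u-\sum_iW_i(\cdot-h_i)\Big\|_6^2\Big)dt\le C_*.
\end{align}
Moreover, for $0\le s\le t\le T$ and $\ell=\log(2+t)$,
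\begin{multline}\label{lawest}
\Big|\int_s^t\Big(b_i-\sum_{j\ne i}W_j(h_i-h_j)\Big)d\tau\Big|\\
\le C_*\Big\{\ell^{1/2}+\ell\,\|b\|_{L^2(s,t)}+\Big(\int_s^t\delta^{-2}d\tau\Big)^{1/2}+\int_s^t\delta^{-5/2}d\tau\Big\}.
\end{multline}
\end{thm}

\section{Preliminary results}

In this section $B$ is one of the balls, placed at the origin, $r$ is its radius, and $s(x)=|x|+x\cdot\e$. The following facts are due to Finn \cite{Fi2}; see also \cite[Chapter X]{Ga1} and \cite{GS}.

\begin{prop}[\cite{Fi2}]\label{finn}
There are $\lambda_0,C>0$ such that, for $0<\lambda\le\lambda_0$, problem \eqref{sta} has a unique solution with
\begin{align}\label{small}
\|\nabla W\|_2+\sup_x\,(1+|x|)|W(x)|\le C\lambda.
\end{align}
It is smooth in $\R^3\setminus B$, and $(1+|x|)(1+s(x))|W(x)|$ is bounded. The force which $B$ exerts on the fluid depends continuously on $\lambda$ and equals $6\pi r\lambda\e+o(\lambda)$ as $\lambda\to0$.
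\end{prop}

By uniqueness, $W$ is invariant under the orthogonal maps that fix $\e$. Hence the torque vanishes and the force has the form $F(\lambda)\e$. For small $g$, we fix $\lambda_i\le Cg$ such that this force equals $F_i\e$ for the $i$-th ball. This defines $W_i$ and $V_i$. We put
\[
\eps=\max_i\lambda_i,
\]
which can be made as small as we wish by decreasing $g_0$. Since $|x|s(x)\ge|x'|^2/2$, we have $|W_i|\le C_g[x]^{-2}$.

Let $E_V$ be the fundamental tensor of the Oseen system $-\Delta X-V\cdot\nabla X+\nabla\Pi=G$, $\nabla\cdot X=0$. Then $E_{\pm\lambda\e}(x)=\lambda E_{\e}(\pm\lambda x)$, and (see \cite[Section VII.3]{Ga1} and \cite{Fa})
\begin{align}\label{kernel}
|E_\e(x)|\le\frac C{|x|(1+s(x))},\qquad
|\nabla E_\e(x)|\le\frac{C\,1_{|x|\le1}}{|x|^2}+\frac C{|x|^{3/2}(1+s(x))^{3/2}}.
\end{align}
For $|x|\ge1$, these bounds are at most $C[x]^{-2}$ and $C[x]^{-3}$. In particular $E_V\in L^{5/2}$ and $\|\nabla E_V\|_{7/5}=C\lambda^{-1/7}$. We also use Oseen's formula
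\begin{align}\label{explicit}
E_{\lambda\e}(x)\e=\frac{e^{-\lambda s(x)/2}}{4\pi|x|}\,\e+\frac1{4\pi\lambda}\nabla\frac{e^{-\lambda s(x)/2}-1}{|x|}.
\end{align}

\begin{lem}\label{conv}
\begin{enumerate}
\item The integral $\int[x]^{-\alpha}[x+y]^{-\beta}dx$ is bounded by a constant multiple of
\begin{itemize}
\item $[y]^{4-\alpha-\beta}$ if $0\le\alpha,\beta<4<\alpha+\beta$,
\item $[y]^{-\beta}$ if $0\le\beta<4<\alpha$,
\item $[y]^{-4}\log(1+[y])$ if $\alpha=\beta=4$.
\end{itemize}
\item Let $Q$ be locally integrable, with $Q=O([x]^{-2})$ and $\nabla Q=O([x]^{-3})$ for large $x$. Let $G$ be the sum of a compactly supported measure and a function that is $O([x]^{-5})$ on $\R^3$. Then, for large $y$,
\[
\int Q(y+x)\,G(dx)=Q(y)\int G+O([y]^{-5/2}).
\]
\end{enumerate}
\end{lem}

\begin{proof}
Divide $\R^3$ into $\{[x]<[y]/2\}$, $\{[x+y]<[y]/2\}$ and the remaining set. On the first set $[x+y]$ is comparable to $[y]$, on the second $[x]$ is comparable to $[y]$, and on the third $[x]$ is comparable to $[x+y]$. Assertion 1 now follows from $|\{[x]\le R\}|\le CR^4$.

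In assertion 2, the second and third sets contribute $O([y]^{-3})$ to $\int(Q(y+x)-Q(y))G(dx)$. On the first set,
\[
Q(y+x)-Q(y)=O\big(\min\{[x]^2[y]^{-3},[y]^{-2}\}\big).
\]
Use the first bound for $[x]\le[y]^{1/2}$ and the second otherwise. Each part contributes $O([y]^{-5/2})$.
\end{proof}

The next lemma applies both to the steady fall and to its adjoint. From now on, $(W,V,\lambda,F)$ stands for one of the $(W_i,V_i,\lambda_i,F_i)$.

\begin{lem}\label{decay}
Let $g$ be small. Suppose that $X\in L^6_\sigma$ satisfies $\nabla X\in L^2\cap L^\infty$ and
\[
-\Delta X\mp V\cdot\nabla X+\nabla\Pi=f+K=:G\quad\text{in }\R^3,
\]
where $f$ is a finite measure on $\overline B$ and $|K|\le2|W||\nabla X|$. Then $X=O([x]^{-2})$ and $\nabla X=O([x]^{-3})$, and
\begin{align}\label{expansion}
X(x)=E_{\pm V}(x)\int G+O([x]^{-5/2})\qquad(|x|\to\infty).
\end{align}
Furthermore,
\begin{align}\label{uniform}
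\|G\|_{\mathcal M}+\lambda^{1/7}\|\nabla X\|_{7/5}\le C\|f\|_{\mathcal M},\qquad
|\widehat X(k)|\le\frac{C\|f\|_{\mathcal M}}{|k|^2+\lambda|k\cdot\e|}.
\end{align}
\end{lem}

\begin{proof}
Since $W\in L^{10/3}$, we have $K\in L^{5/4}$, and hence $E_{\pm V}*G\in L^{5/2}+L^5$. The difference $X-E_{\pm V}*G$ solves the homogeneous system. Its Fourier transform is therefore supported at the origin, and so it vanishes.

Suppose that $\nabla X=O([x]^{-\alpha})$. Then $K=O([x]^{-2-\alpha})$. By \eqref{kernel} and Lemma \ref{conv}, we get $\nabla X=O([x]^{-1-\alpha})$ if $0\le\alpha<2$, and $\nabla X=O([x]^{-3})$ if $\alpha>2$. Taking $\alpha=0,1,3/2,5/2$ in turn gives $\nabla X=O([x]^{-3})$ and $K=O([x]^{-5})$. The second part of Lemma \ref{conv} yields \eqref{expansion}, and with it the bound for $X$.

Finally, Young's inequality and \eqref{small} give
\[
\|\nabla X\|_{7/5}\le C\lambda^{-1/7}(\|f\|_{\mathcal M}+\|K\|_1),\qquad
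\|K\|_1\le2\|W\|_{7/2}\|\nabla X\|_{7/5}\le C\lambda\|\nabla X\|_{7/5}.
\]
All these norms are finite, so the first bound in \eqref{uniform} follows for small $\lambda$. The second follows from $\widehat X=\widehat{\mathbb PG}/(|k|^2\mp iV\cdot k)$.
\end{proof}

If $X$ and $\widetilde X$ both decay as in Lemma \ref{decay}, then their product is in $L^{3/2}$ and its gradient is in $L^1$. Consequently
\begin{align}\label{parts}
\int\nabla(X\otimes\widetilde X)=0.
\end{align}

Normalize $P$ to have mean zero on $\{r<|x|<2r\}$, and extend it by zero to $B$. Then $W$ solves the equation of Lemma \ref{decay} with the upper sign, with $K=-W\cdot\nabla W$, and with a measure $f$ that has a smooth density on $\partial B$. Local regularity for the Stokes system and \eqref{small} give $\|f\|_{\mathcal M}+\|\nabla W\|_\infty\le C\lambda$. By density,
\begin{align}\label{Wweak}
\int\big(\nabla W:\nabla\varphi-(V\cdot\nabla W)\cdot\varphi-W\cdot(W\cdot\nabla\varphi)\big)=\langle f,\varphi\rangle\qquad(\varphi\in\X).
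\end{align}
The right-hand side equals $F\e\cdot\varphi(0)$ if $\varphi$ is rigid on $B$. By \eqref{parts}, $\int K=0$. Hence
\begin{align}\label{Wasy}
|\nabla W|\le C_g[x]^{-3},\qquad W=F\,E_V\e+O([x]^{-5/2}),\qquad\|G\|_{\mathcal M}\le C\lambda.
\end{align}
The integral of $(|k'|^2+\lambda|k\cdot\e|)^{-5/4}$ with respect to $k\cdot\e$ equals $8\lambda^{-1}|k'|^{-1/2}$. Thus \eqref{uniform} and the Hausdorff-Young inequality give
\begin{align}\label{heat}
\|\nabla^je^{\tau\Delta}W\|_5\le C\lambda^{1/5}\tau^{-3/5-j/2}\qquad(\tau>0,\ 0\le j\le4).
\end{align}

We now construct the adjoint field.

\begin{lem}\label{adjoint}
Let $g$ be small and let $\nu$ be a unit vector. There are a solenoidal field $Z$ that is rigid on $B$, a vector $\eta$, and a measure $f^*$ on $\overline B$ with bounded densities on $B$ and $\partial B$, with the following properties.
\begin{enumerate}
\item For $\varphi\in\X$,
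\begin{align}\label{Zweak}
\int\big(\nabla\varphi:\nabla Z+\varphi\cdot((V-W)\cdot\nabla Z)-W\cdot(\varphi\cdot\nabla Z)\big)=\langle f^*,\varphi\rangle.
\end{align}
The right-hand side equals $\eta\cdot\varphi(0)$ if $\varphi$ is rigid on $B$.
\item For all $a\in\R^3$,
\begin{align}\label{normal}
\eta\cdot a+\int W\cdot(a\cdot\nabla Z)=\nu\cdot a.
\end{align}
\item We have $|Z|\le C_g[x]^{-2}$ and $|\nabla Z|\le C_g[x]^{-3}$. For $R\ge2$,
\begin{align}\label{Zcut}
\|Z-e^{R\Delta}Z\|_2^2\le C_g\log R,\qquad
\|e^{R\Delta}Z\|_{W^{1,\infty}}+\|\nabla e^{R\Delta}Z\|_{H^1}\le C_gR^{-1/2}.
\end{align}
\item For every $j$, $\ \sup_y\int|W_j(x+y)||Z(x)|\,dx\le C_g$.
\end{enumerate}
\end{lem}

\begin{proof}
First let $\eta$ be a unit coordinate vector. We solve \eqref{Zweak}, with right-hand side $\eta\cdot\varphi(0)$, for test functions $\varphi\in C^\infty_{0,\sigma}$ that are rigid on $B$. For $Z=\varphi$, Hardy's inequality and \eqref{small} show that the left-hand side is at least $(1-C\lambda)\|\nabla\varphi\|_2^2$. Also $|\varphi(0)|\le C\|\nabla\varphi\|_2$, because $\varphi(0)$ is the mean of $\varphi$ over $B$. The Galerkin method therefore gives a solution $Z\in L^6_\sigma$, rigid on $B$, with $\|\nabla Z\|_2\le C$.

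Outside $B$, the field $Z$ solves a Stokes system with smooth lower order coefficients that are bounded uniformly in $\lambda$, and it has rigid boundary values. By local regularity it is smooth up to $\partial B$, its gradient is bounded, and
\[
-\Delta Z+V\cdot\nabla Z+\nabla\Pi=f^*+W\cdot\nabla Z+(\nabla Z)^\top W\quad\text{in }\R^3.
\]
Here $f^*$ has the stated form and $\|f^*\|_{\mathcal M}\le C$. Lemma \ref{decay} with the lower sign gives the pointwise bounds, and \eqref{Zweak} extends to $\X$ by density.

By \eqref{small} and \eqref{uniform},
\[
\Big|\int W\cdot(a\cdot\nabla Z)\Big|\le|a|\,\|W\|_{7/2}\|\nabla Z\|_{7/5}\le C\lambda^{6/7}|a|.
\]
For small $\lambda$, the three linear forms on the left of \eqref{normal} that correspond to the three coordinate vectors $\eta$ are thus linearly independent. A linear combination of the three solutions satisfies \eqref{normal}.

By \eqref{uniform}, the integral of $|\widehat Z|^2$ over $\{q\le|k|\le2q\}$ is at most $C_g\min\{1,q^{-1}\}$. Summing over dyadic $q$ gives the $L^2$ bounds in \eqref{Zcut}. The $W^{1,\infty}$ bound follows from $Z\in L^3$.

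For assertion 4 we use that the wakes of $W_j$ and $Z$ point in opposite directions. Put
\[
\theta(z)=(1+|z|)^{-1/2}1_{z>0}+(1+|z|)^{-3/4}.
\]
By \eqref{kernel} and \eqref{expansion}, the $L^2$ norms of $Z$ and $W_j$ on the plane $x\cdot\e=z$ are at most $C_g\theta(z)$ and $C_g\theta(-z)$, respectively. By the Schwarz inequality on each plane, the integral in assertion 4 is at most $C_g(\theta*\theta)(-y\cdot\e)$. The function $\theta*\theta$ is bounded. Indeed, $\int_0^z(z-z')^{-1/2}z'^{-1/2}dz'=\pi$, and the other terms are bounded by H\"older's inequality with exponents $3$ and $3/2$.
\end{proof}

Finally, we need a device that makes a solenoidal field constant on a moving ball; compare the restriction operator in \cite{FRZ}. Fix $\chi_i\in C_0^\infty(\{|y|<2r_i\})$ equal to $1$ near $\{|y|\le r_i\}$. For a field $A$ that is solenoidal on $B_i^*$, set $y=x-h_i$ and
\[
\C_iA=\nabla\times\Big(\chi_i(y)\int_0^1\vartheta\,\big(A(h_i+\vartheta y)-A(h_i)\big)\times y\,d\vartheta\Big).
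\]
The curl of the integral is $A-A(h_i)$. Hence $\C_iA$ is solenoidal, is supported in $B_i^*$, and equals $A-A(h_i)$ on $B_i$. Moreover,
\begin{align}\label{corr}
\begin{aligned}
&\|\C_iA\|_{C^j}\le C\|A-A(h_i)\|_{C^j(B_i^*)}\qquad(j=0,1),\\
&\partial_t\C_iA=\C_i(\partial_tA+\dot h_i\cdot\nabla A)-\dot h_i\cdot\nabla\C_iA.
\end{aligned}
\end{align}

\section{Proof of the main theorems}

We begin with the correction of the far wakes and the energy estimate, and deduce Theorem \ref{law}. Two further lemmas then lead to Theorems \ref{main} and \ref{simplex}.

Given a weak solution, put $U_i(t)=W_i(\cdot-h_i(t))$ and $S_i(t)=e^\Delta U_i(t)$, and define
\begin{align}\label{Ydef}
Y(t)=-\sum_ie^{(1+t)\Delta}U_i(0)+\sum_i\int_0^tb_i(s)\cdot\nabla e^{(1+t-s)\Delta}U_i(s)\,ds.
\end{align}
This field is solenoidal and smooth in $x$, and it satisfies $\partial_tY-\Delta Y=\sum_ib_i\cdot\nabla S_i$.

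\begin{lem}\label{key}
The field $Y+\sum_iS_i$ vanishes at $t=0$ and is locally Lipschitz in time with values in $H^j$ for every $j$. For $0\le t<T_*$,
\begin{align}
&\|Y(t)\|_{3,\infty}+\|Y(t)\|_{W^{2,\infty}}\le C\eps,\label{Y1}\\
&\|Y(t)\|_{W^{3,5}}\le C\eps^{1/5}\Big\{(1+t)^{-3/5}+\int_0^t(1+t-s)^{-11/10}|b(s)|\,ds\Big\}.\label{Y2}
\end{align}
\end{lem}

\begin{proof}
Estimate \eqref{Y2} follows from \eqref{Ydef} and \eqref{heat}. Let $G_i$ be the measure in \eqref{Wasy} for $W_i$, so that $-\Delta W_i-V_i\cdot\nabla W_i=\mathbb PG_i$. Differentiating $e^{(1+t-s)\Delta}U_i(s)$ in $s$ and integrating, we find
\begin{align}\label{Yalt}
Y(t)+\sum_iS_i(t)=\sum_i\int_0^te^{(1+t-s)\Delta}\mathbb PG_i(\cdot-h_i(s))\,ds.
\end{align}
For $p=2$ and $p=\infty$ we have
\[
\|\nabla^je^{\tau\Delta}\mathbb PG_i\|_p\le C\eps\,\tau^{-\frac j2-\frac32(1-\frac1p)}.
\]
This gives the first assertion and bounds \eqref{Yalt} by $C\eps$ in $W^{2,\infty}$.

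Now fix any $\tau_0>0$. The part of \eqref{Yalt} with $t-s<\tau_0$ has $L^2$ norm at most $C\eps\tau_0^{1/4}$. The remaining part has $L^\infty$ norm at most $C_1\eps\tau_0^{-1/2}$. By Chebyshev's inequality, the set where the modulus of \eqref{Yalt} exceeds $2C_1\eps\tau_0^{-1/2}$ has measure at most $C\tau_0^{3/2}$. Thus \eqref{Yalt} is bounded by $C\eps$ in weak $L^3$. By \eqref{small}, the $S_i$ satisfy the same two bounds, and \eqref{Y1} follows.
\end{proof}

By Lemma \ref{conv}, $\|U_j\otimes U_k\|_2\le C_g\delta^{-2}(\log(1+\delta))^{1/2}$ for $j\ne k$. We can therefore choose $\delta_*$ so large that $\delta\ge\delta_*$ implies that the $B_i^*$ are disjoint and that
\begin{align}\label{far}
\|U_j\otimes U_k\|_2+\|U_j\|_{C^1(B_k^*)}\le\delta^{-7/4}\le\eps\qquad(j\ne k).
\end{align}
When $\delta\ge\delta_*$, define
\[
\overline U=\sum_jU_j+Y,\quad A_i=\overline U-U_i,\quad c=\sum_i\C_iA_i,\quad U=\overline U-c,\quad w=u-U.
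\]
On $B_i$, the field $U$ equals the constant vector $V_i+A_i(h_i)$. We also set
\[
\gamma=\|Y\|_{W^{3,5}}+\delta^{-7/4},\qquad n=\|\nabla w\|_2+|b|+\gamma.
\]

\begin{prop}\label{en}
If $g_0$ is small enough, $T<T_*$, and $\delta\ge\delta_*$ on $[0,T]$, then
\[
\sup_{[0,T]}\|w\|_2^2+\int_0^Tn^2dt\le C\Big(1+\|u_0\|_2^2+\int_0^T\delta^{-7/2}dt\Big).
\]
\end{prop}

\begin{proof}
We have $\partial_tA_i=-\sum_{j\ne i}\dot h_j\cdot\nabla U_j+\Delta Y+\sum_jb_j\cdot\nabla S_j$. From \eqref{corr}, \eqref{Y1}, \eqref{far} and the embedding $W^{3,5}\subset W^{2,\infty}$, we obtain
\begin{align}\label{cest}
\|c\|_{C^1}+|A_i(h_i)|\le C\min\{\gamma,\eps\},\qquad
\|\partial_tc\|_\infty+\Big|\frac d{dt}A_i(h_i)\Big|\le C(\gamma+\eps|b|).
\end{align}
Since $w$ is rigid on $B_i$, Sobolev's inequality gives $|w(h_i)|+\|w\|_{L^2(B_i^*)}\le C\|\nabla w\|_2$. As $b_i=w(h_i)+A_i(h_i)$, it follows that
\begin{align}\label{best}
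|b|\le C(\|\nabla w\|_2+\gamma).
\end{align}

Next, $\|U_i-S_i\|_2\le\|\nabla W_i\|_2\le C\eps$. Together with Lemma \ref{key}, this shows that $U$ is a test field and that $\|U(0)\|_2\le C\eps$. We also have
\[
\frac d{dt}\,\frac12\int\rho|U|^2=\int\rho U\cdot(\partial_tU+u\cdot\nabla U).
\]
Add the time integral of this identity to \eqref{energy} and subtract \eqref{weak} with $\varphi=U$. The result is
\begin{align}\label{rel}
\Big[\frac12\int\rho|w|^2\Big]_0^t+\int_0^t\|\nabla w\|_2^2\,d\tau\le-\int_0^t\mathcal R\,d\tau,
\end{align}
where
\[
\mathcal R=\int\big(\rho(\partial_tU+u\cdot\nabla U)\cdot w+\nabla U:\nabla w\big)-\sum_iF_i\e\cdot w(h_i).
\]
We use $\partial_tU_i=-(V_i+b_i)\cdot\nabla U_i$, the equation for $Y$, and \eqref{Wweak} with $\varphi=w(\cdot+h_i)$. The weights cancel, and we are left with
\begin{align*}
\mathcal R={}&\sum_i\int(U_i-S_i)\cdot(b_i\cdot\nabla w)
-\int\Big(\overline U\cdot(u\cdot\nabla w)-\sum_iU_i\cdot(U_i\cdot\nabla w)\Big)\\
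&-\int\big((\partial_tc+u\cdot\nabla c)\cdot w+\nabla c:\nabla w\big)+\sum_im_i\,w(h_i)\cdot\frac d{dt}A_i(h_i).
\end{align*}
The first term is bounded by $C\eps|b|\|\nabla w\|_2$. In the second we write $u=w+\overline U-c$. By \eqref{small} and \eqref{Y1}, the fields $U_j$ and $Y$ have norms at most $C\eps$ in weak $L^3$ and in $L^\infty$, and hence in $L^{10/3}$. The H\"older and Sobolev inequalities in Lorentz spaces give $\|\overline U\otimes w\|_2\le C\eps\|\nabla w\|_2$. Moreover,
\[
\Big\|\overline U\otimes\overline U-\sum_iU_i\otimes U_i\Big\|_2+\|\overline U\otimes c\|_2
\le C\big(\delta^{-7/4}+\eps\|Y\|_5+\eps\gamma\big)\le C\gamma.
\]
The last two terms of $\mathcal R$ are estimated by \eqref{cest}, using $u=w+U$ and $\|U\|_\infty\le C\eps$. With \eqref{best}, we conclude that
\[
|\mathcal R|\le C\eps\|\nabla w\|_2^2+C\gamma\|\nabla w\|_2.
\]
For small $\eps$, \eqref{rel} and \eqref{best} now give
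\[
\sup_{[0,T]}\|w\|_2^2+\int_0^Tn^2dt\le C\Big(1+\|u_0\|_2^2+\int_0^T\gamma^2dt\Big).
\]
By \eqref{Y2} and Young's inequality,
\[
\int_0^T\gamma^2dt\le C\eps^{2/5}\Big(1+\int_0^T|b|^2dt\Big)+2\int_0^T\delta^{-7/2}dt.
\]
The integral of $|b|^2$ is finite, so it can be absorbed if $\eps$ is small. The required smallness depends neither on $u_0$ nor on $T$.
\end{proof}

\noindent{\bf Proof of Theorem \ref{law}.}
In this proof, the constants implicit in $O(\cdot)$ depend only on the balls, $g$ and $M$. Put
\[
v=u-\sum_jU_j=(w-c)+Y.
\]
By Proposition \ref{en}, we have $\int_0^Tn^2=O(1)$, $\|w-c\|_2=O(1)$ and $\dot h=O(1)$. Also $\|\nabla(w-c)\|_2+\|v\|_6=O(n)$, which proves \eqref{L2}. We shall further use $\|u\|_{L^2(B_j^*)}=O(1)$, $\|\nabla u\|_{L^2(B_j^*)}=O(1+n)$, and the bound $\|u(\tau)\|_2^2=O(1+\tau)$, which follows from \eqref{energy}.

Fix $i$, a unit vector $\nu$, and times $s\le t$. Let $Z,\eta,f^*$ be given by Lemma \ref{adjoint} for the $i$-th ball. Set
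\[
R=(2+t)^4,\qquad\Phi(\tau)=Z(\cdot-h_i(\tau)),\qquad\Phi^\flat=e^{R\Delta}\Phi,\qquad a=\sum_{j\ne i}W_j(h_i-h_j),
\]
and define
\[
\F(\varphi)=\int\big(u\cdot((u-\dot h_i)\cdot\nabla\varphi)-\nabla u:\nabla\varphi\big)+\sum_jF_j\e\cdot\varphi(h_j).
\]
We shall bound the time integral of $\F(\Phi)$ by means of \eqref{weak}, and then identify $\F(\Phi)$ with $-\nu\cdot(b_i-a)$ up to errors.

\medskip
\emph{Step 1: pairings with $Z$.} The functions $\Theta_j(y)=\int W_j(x)\cdot Z(x-y)\,dx$ are bounded, by assertion 4 of Lemma \ref{adjoint}. Put $\Lambda(\tau,y)=\int Y(\tau,x)\cdot Z(x-y)\,dx$. By \eqref{Ydef} and Fubini's theorem,
\[
\Lambda(\tau,y)=-\sum_j(e^{(1+\tau)\Delta}\Theta_j)(y-h_j(0))
+\sum_j\int_0^\tau b_j(\tau')\cdot(\nabla e^{(1+\tau-\tau')\Delta}\Theta_j)(y-h_j(\tau'))\,d\tau'.
\]
We use $\|\nabla^ke^{\tau\Delta}\Theta_j\|_\infty=O(\tau^{-k/2})$ for $k=0,1,2$, together with $\|b\|_{L^2(0,T)}=O(1)$. The Schwarz and Young inequalities in time give
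\begin{align}\label{Lambda}
\sup_{\tau\le t}\|\Lambda(\tau)\|_\infty=O(\ell^{1/2}),\qquad
\Big(\int_0^t\|\nabla_y\Lambda(\tau)\|_\infty^2\,d\tau\Big)^{1/2}=O(\ell).
\end{align}
Write $u=\sum_jU_j+Y+(w-c)$. The pairings of these three parts with $\Phi-\Phi^\flat$ are $O(1)$, $O(\ell^{1/2})$ and $O(\ell^{1/2})$. This follows from the boundedness of $\Theta_j$, from \eqref{Lambda} and from \eqref{Zcut}, since $e^{R\Delta}$ is a contraction on $L^\infty$. Hence
\begin{align}\label{bdry}
\int u\cdot(\Phi-\Phi^\flat)=O(\ell^{1/2})\qquad(0\le\tau\le t).
\end{align}

\emph{Step 2: the weak formulation.} The field
\[
\varphi=\Phi-\Phi^\flat+\C_i\Phi^\flat-\sum_{j\ne i}\C_j(\Phi-\Phi^\flat)
\]
is a test field. The terms containing $\C_i$ or $\C_j$ are supported in $\bigcup_jB_j^*$ and vanish at the centers. By \eqref{corr} and \eqref{Zcut}, they and their first derivatives in space and time are $O(\delta^{-3}+R^{-1/2})$.

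Consider the contribution of $\rho-1$ to the right-hand side of \eqref{weak}. On $B_j$ with $j\ne i$, the field $\varphi$ is independent of $x$ and has time derivative $O(\delta^{-3}+R^{-1/2})$. On $B_i$, we have $\varphi=a_0+a_1\times(x-h_i)$ with constant vectors $a_0,a_1$. The contribution of $B_i$ is thus a multiple of $\int_{B_i}u\cdot(a_1\times(u-\dot h_i))$, which is zero because $u$ has mean $\dot h_i$ on $B_i$. Therefore \eqref{weak} and \eqref{bdry} give
\[
\int_s^t\F(\Phi-\Phi^\flat)\,d\tau=O\Big(\ell^{1/2}+\int_s^t(\delta^{-3}+R^{-1/2})(1+n)\,d\tau\Big).
\]
After integrating the viscous term by parts, \eqref{Zcut} yields $\F(\Phi^\flat)=O((1+t)R^{-1/2})$. By the choice of $R$, we obtain
\begin{align}\label{step2}
\int_s^t\F(\Phi)\,d\tau=O\Big(\ell^{1/2}+\int_s^t\delta^{-3}(1+n)\,d\tau\Big).
\end{align}

\emph{Step 3: evaluation of $\F(\Phi)$.} The field $\Phi$ is rigid on $B_i$, and it differs from a constant by $O(\delta^{-3})$ on every other ball. Hence \eqref{Wweak} and \eqref{parts} give, for every $j$,
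\[
\int\big(U_j\cdot(U_j\cdot\nabla\Phi)-\nabla U_j:\nabla\Phi\big)+F_j\e\cdot\Phi(h_j)=\int U_j\cdot(V_j\cdot\nabla\Phi)+O(\delta^{-3}).
\]
Insert $u=\sum_jU_j+v$ into $\F(\Phi)$, use these identities, and apply \eqref{Zweak} to $v(\cdot+h_i)\in\X$. For almost every time, we get $\F(\Phi)=I_1+\dots+I_6+O(\delta^{-3})$, where
\begin{align*}
I_1&=-\langle f^*,v(\cdot+h_i)\rangle,\qquad\qquad\quad I_2=-\int U_i\cdot(b_i\cdot\nabla\Phi),\\
I_3&=\sum_{j\ne k}\int U_j\cdot(U_k\cdot\nabla\Phi),\qquad\ \,
I_4=\sum_{j\ne i}\int U_j\cdot((V_j-\dot h_i)\cdot\nabla\Phi),\\
I_5&=\int v\cdot(v\cdot\nabla\Phi)+\sum_{j\ne i}\int\big(v\cdot(U_j\cdot\nabla\Phi)+U_j\cdot(v\cdot\nabla\Phi)\big),\\
I_6&=-\int v\cdot(b_i\cdot\nabla\Phi).
\end{align*}

On $\overline{B_i}$ we have $v=b_i-a+\omega_i\times(x-h_i)+O(\delta^{-3})$. Thus
\[
I_1=-\eta\cdot(b_i-a)+O(\delta^{-3}).
\]

In $I_3$, first let $j$ and $k$ both differ from $i$. At each point, at most one of $[x-h_i]$, $[x-h_j]$, $[x-h_k]$ is smaller than $\delta/2$. The three regions where one of them is smaller contribute $O(\delta^{-4}\delta)$, $O(\delta^{-5}\delta^2)$ and $O(\delta^{-5}\delta^2)$. On the remaining set, the integrand is bounded by a multiple of the sum of the three quantities raised to the power $-7$. These terms are therefore $O(\delta^{-3})$.

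If one of the two indices is $i$ and the other is $j$, we apply the second part of Lemma \ref{conv} with $Q=W_j$, $y=h_i-h_j$ and $G=W_i\otimes\nabla Z$, enlarging $\delta_*$ if necessary. This replaces $U_j$ by the constant $W_j(h_i-h_j)$ with an error $O(\delta^{-5/2})$. Since $\int W_i\cdot\nabla Z=0$ by \eqref{parts}, we find
\[
I_3=\int W_i\cdot(a\cdot\nabla Z)+O(\delta^{-5/2}).
\]
By \eqref{normal},
\begin{align}\label{mainterm}
I_1+I_2+I_3=-\nu\cdot(b_i-a)+O(\delta^{-5/2}).
\end{align}

In $I_4$ we write $V_j-\dot h_i=(\dot h_j-\dot h_i)-b_j$. Lemma \ref{conv} gives $\int|U_j||\nabla\Phi|=O(\delta^{-1})$, and so
\[
I_4=\frac d{d\tau}\sum_{j\ne i}\Theta_j(h_i-h_j)+O(n\delta^{-1}).
\]
The first term has a bounded time integral. Since $\nabla Z\in L^{3/2}$, and since Lemma \ref{conv} gives $\||U_j||\nabla\Phi|\|_{6/5}=O(\delta^{-5/3})$, we have
\[
I_5=O(n^2+n\delta^{-1}).
\]

Finally, we use $v=(w-c)+Y$ and integrate by parts to write
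\[
I_6=\int(b_i\cdot\nabla(w-c))\cdot(\Phi-\Phi^\flat)-\int(w-c)\cdot(b_i\cdot\nabla\Phi^\flat)+b_i\cdot\nabla_y\Lambda(\tau,h_i).
\]
By \eqref{Zcut} and \eqref{Lambda},
\[
\int_s^t|I_6|\,d\tau=O\Big(\int_s^t|b|\big(\ell^{1/2}n+R^{-1/2}+\|\nabla_y\Lambda\|_\infty\big)d\tau\Big)=O\big(\ell\,\|b\|_{L^2(s,t)}\big).
\]
We combine these estimates with \eqref{step2} and \eqref{mainterm}. Since $\int_s^tn^2=O(1)$ and $\int_s^tn\delta^{-1}=O((\int_s^t\delta^{-2})^{1/2})$, we obtain \eqref{lawest} for the component along $\nu$. Three choices of $\nu$ complete the proof.\qed

\medskip
The next lemma improves the square integrability of $b$ to pointwise convergence.

\begin{lem}\label{pointwise}
Suppose that $T_*=\infty$, that \eqref{hyp} holds for all $T$, and that $\delta(t)\to\infty$. Then $\dot h_i(t)\to V_i$ and $\omega_i(t)\to0$.
\end{lem}

\begin{proof}
Since $b\in L^2(0,\infty)$, estimate \eqref{Y2} shows that $\gamma(t)\to0$. Hence $(u-U_i-w)(t,\cdot+h_i(t))\to0$ locally uniformly. The vectors $b_i$ and $\omega_i$ are bounded linear functionals of the restriction of $u-U_i$ to $B_i$. It therefore suffices to prove that $w(t,\cdot+h_i(t))$, which is bounded in $L^2$, tends weakly to zero.

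Let $B=\{|x|<r_i\}$, and let $\varphi\in C^\infty_{0,\sigma}$ be rigid on $B$. Put
\[
J(t)=\int\rho\,(u-U_i)\cdot\varphi(x-h_i(t))\,dx.
\]
For large $t$, the support of $\varphi(\cdot-h_i)$ meets no other ball. Then \eqref{weak} shows that $J$ is Lipschitz, because $\dot h_i$ and the local $L^2$ norms of $u$ are bounded. Also $J=O(n)$ is square integrable. Hence $J(t)\to0$.

Consequently every weak limit point $z$ satisfies $\int(1+(\rho_i-1)1_B)\,z\cdot\varphi=0$ for all such $\varphi$. The field $z$ belongs to $L^2_\sigma$ and is rigid on $B$. By dilation, mollification and truncation, it is an $L^2$ limit of such fields $\varphi$. Thus $z=0$.
\end{proof}

We also need the stability of \eqref{flow} under decaying perturbations. The argument is a standard use of the inequality of \L ojasiewicz \cite{Lo}; compare \cite{HT}.

\begin{lem}\label{grad}
Let $\xi$ satisfy (b) of Definition \ref{adm}, let $\Gamma$ be the closure of its orbit, and let $\varrho>0$ be small. There is $\varrho'>0$ with the following property. If $\zeta\in C^1([0,\sigma_*))$ satisfies
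\[
|\zeta(0)-\xi|\le\varrho',\qquad\Big|\frac{d\zeta}{d\sigma}+\zeta-\G(\zeta)\Big|\le\varrho'e^{-\sigma/2},
\]
then ${\rm dist}(\zeta(\sigma),\Gamma)\le\varrho$ for all $\sigma<\sigma_*$. If $\sigma_*=\infty$, then $\zeta$ converges to a local minimizer $\xi^\infty$ of $\HH$ with $\HH(\xi^\infty)=\HH(\xi^*)$.
\end{lem}

\begin{proof}
We may use the metric $\sum_i\kappa_i|\zeta_i|^2$ for lengths and gradients. Since $\HH$ is analytic, there are an open ball $\mathcal O$ about $\xi^*$ of radius at most $\varrho$, an exponent $\vartheta\in[1/2,1)$ and a constant $C_2$ such that, on $\mathcal O$,
\[
0\le\HH-\HH(\xi^*)\le1,\qquad(\HH-\HH(\xi^*))^\vartheta\le C_2|\nabla\HH|.
\]
Put $q=\varrho'e^{-\sigma/2}\le1$ and $\mathcal E=\HH(\zeta)-\HH(\xi^*)+q^2$. As long as $\zeta\in\mathcal O$,
\[
\frac{d\mathcal E}{d\sigma}\le-|\nabla\HH|^2+q|\nabla\HH|-q^2\le-\frac14(|\nabla\HH|+q)^2,\qquad
\mathcal E^\vartheta\le C_2|\nabla\HH|+q.
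\]
It follows that
\[
\Big|\frac{d\zeta}{d\sigma}\Big|\le|\nabla\HH|+q\le-C_3\frac d{d\sigma}\mathcal E^{1-\vartheta}.
\]
Choose $\sigma_1$ large and then $\varrho'$ small. By Gronwall's inequality, $\zeta$ stays within $\varrho$ of $\Gamma$ up to $\sigma_1$. Moreover, $|\zeta(\sigma_1)-\xi^*|+C_3\mathcal E(\sigma_1)^{1-\vartheta}$ is less than half the radius of $\mathcal O$. The last display then shows that $\zeta$ remains in $\mathcal O$ and has finite length.

If $\sigma_*=\infty$, the limit is a critical point, since $|\nabla\HH(\zeta)|$ is integrable. Every critical point in $\mathcal O$ has the value $\HH(\xi^*)$ and is therefore a local minimizer.
\end{proof}

\noindent{\bf Proof of Theorem \ref{main}.}
Put
\[
x_i(t)=h_i(t)-tV_i,\qquad L(t)=(L^3+3t)^{1/3},\qquad\sigma=\log(L(t)/L).
\]
By admissibility, there are $\varrho,c_0>0$ with two properties. First, $|(\zeta_i-\zeta_j)'|\ge c_0$ whenever $i\sim j$ and ${\rm dist}(\zeta,\Gamma)\le3\varrho$. Second,
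\begin{align}\label{lines}
|L(\xi_i-\xi_j)+t(V_i-V_j)|\ge3c_0(L+t)\qquad(\lambda_i\ne\lambda_j,\ t\ge0).
\end{align}
Let $[0,T)\subset[0,T_*)$ be the largest interval on which
\begin{align}\label{boot}
{\rm dist}\big(x(t)/L(t),\Gamma\big)<2\varrho,\qquad|h_i(t)-h_j(t)|>c_0(L+t)\quad(\lambda_i\ne\lambda_j).
\end{align}
It is not empty if $L_0$ is large. In the proof of (i) and (ii), implicit constants are independent of $L$ and $T$.

On $[0,T)$ we have $\delta\ge\min\{c_0L(t),(c_0(L+t))^{1/2}\}$. Since $dL(t)/dt=L(t)^{-2}$ and $\log(2+t)=O(L(t)^{1/2})$, this gives
\[
\int_0^t\delta^{-7/2}=O(L^{-1/2}),\qquad\int_0^t\delta^{-2}=O(L(t)),\qquad\int_0^t\delta^{-5/2}=O(L(t)^{1/2}).
\]
For large $L_0$, Theorem \ref{law} therefore applies on every compact subinterval $[0,t]$ of $[0,T)$, and the right-hand side of \eqref{lawest} is $O(L(t)^{1/2})$.

Let $y=h_i-h_j$. If $\lambda_i\ne\lambda_j$, then $W_j(y)=O((L+t)^{-1})$. If $i\sim j$, then $|y|$ and $|y'|$ are both comparable to $L(t)$, and so is $s(y)$. In this case \eqref{Wasy}, \eqref{explicit} and \eqref{kappa} give
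\[
W_j(y)=\kappa_j\frac y{|y|^3}+O(L(t)^{-5/2}).
\]
Consequently \eqref{lawest} with $s=0$ becomes
\begin{align}\label{ode}
x(t)=\widetilde x(t)+O(L(t)^{1/2}),\qquad\widetilde x(t):=x(0)+\int_0^t\G(x(\tau))\,d\tau.
\end{align}
The function $\G$ is homogeneous of degree $-2$ and is smooth within distance $3\varrho$ of $\Gamma$. Hence $\zeta=\widetilde x/L(t)$ satisfies
\[
\frac{d\zeta}{d\sigma}=-\zeta+\G\big(x/L(t)\big)=-\zeta+\G(\zeta)+O(L^{-1/2}e^{-\sigma/2}).
\]
For large $L_0$, Lemma \ref{grad} and \eqref{ode} give ${\rm dist}(x/L(t),\Gamma)\le3\varrho/2$ on $[0,T)$. From \eqref{ode} we also have
\[
|x(t)-L\xi|\le L/L_0+O\big(tL^{-2}+L(t)^{1/2}\big)=O\big(L_0^{-1/2}(L+t)\big).
\]
By \eqref{lines}, it follows that $|h_i-h_j|\ge2c_0(L+t)$ for $\lambda_i\ne\lambda_j$, if $L_0$ is large.

Both inequalities in \eqref{boot} have been improved, so $T=T_*$. All mutual distances of the centers remain at least $c_0L$, and hence $T_*=\infty$. Assertion (i) now follows from \eqref{L2} and Lemma \ref{pointwise}. Assertion (ii) follows from Lemma \ref{grad} and \eqref{ode}.

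It remains to prove (iii), and implicit constants may now depend on the solution. Since all $\lambda_i$ are different, $\delta^2\ge c_0(L+t)$. Thus \eqref{lawest} gives $x(t)=O(\log t)$, and so
\[
y=h_i-h_j=(\lambda_i-\lambda_j)t\,\e+O(\log t).
\]
If $\lambda_j>\lambda_i$, then $s(y)=O(t^{-1}\log^2t)\to0$. If $\lambda_j<\lambda_i$, then $s(y)\to\infty$. Since $|\nabla s|^2=2s/|x|$, the gradient term in \eqref{explicit} is $O(|x|^{-3/2})$. By \eqref{Wasy}, we obtain
\[
\sum_{j\ne i}W_j(h_i-h_j)=\frac{\mu_i\e+o(1)}t.
\]
Apply \eqref{lawest} on $[t_0,t]$ with $t_0$ fixed. The two terms containing $\delta$ are $O((\log t)^{1/2})$. Hence
\[
\limsup_{t\to\infty}\frac{|h_i(t)-tV_i-\mu_i(\log t)\e|}{\log t}\le C_*\|b\|_{L^2(t_0,\infty)}.
\]
The right-hand side tends to zero as $t_0\to\infty$, which proves (iii).\qed

\medskip
\noindent{\bf Proof of Theorem \ref{simplex}.}
Let $d_{ij}=|\zeta_i-\zeta_j|$, and let $\bar\zeta$ be the barycenter of the $\zeta_i$. Then
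\[
\HH=\frac{N\kappa}2|\bar\zeta|^2+\kappa\sum_{i<j}\Big(\frac{d_{ij}^2}{2N}+\frac\kappa{d_{ij}}\Big).
\]
Since $N\le4$, the global minimizers are exactly the centered regular simplices with edge $d_0=(N\kappa)^{1/3}$. Along \eqref{flow}, $\HH$ decreases, so each orbit is bounded and stays away from collisions. By \cite{Lo}, it converges to a critical point $\xi^*$.

Suppose that the $\xi_i$ are affinely independent, which holds for almost every $\xi$. Let $\mathcal A(\sigma)$ be the $(N-1)$-dimensional volume of the simplex $\zeta(\sigma)$. Equation \eqref{flow} reads $d\zeta/d\sigma=(\mathcal L-I)\zeta$, where $\mathcal L$ is the Laplacian of the complete graph with weights $\kappa d_{ij}^{-3}$. Liouville's formula for the edge vectors $\zeta_i-\zeta_N$ gives
\[
\frac d{d\sigma}\log\mathcal A={\rm tr}\,\mathcal L-(N-1)=2\sum_{i<j}\Big(\frac\kappa{d_{ij}^3}-\frac1N\Big).
\]
We evaluate this at $\xi^*$ by a trace argument of the kind used for central configurations \cite{Mo}. Criticality under dilations gives $\sum_{i<j}d_{ij}^2(\kappa d_{ij}^{-3}-1/N)=0$. Therefore
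\[
d_0^2\sum_{i<j}\Big(\frac\kappa{d_{ij}^3}-\frac1N\Big)=\sum_{i<j}(d_0^2-d_{ij}^2)\Big(\frac\kappa{d_{ij}^3}-\frac1N\Big).
\]
Each term on the right is positive unless $d_{ij}=d_0$. If $\xi^*$ were not a regular simplex with edge $d_0$, then $\mathcal A$ would grow exponentially, which is impossible for a bounded orbit. Hence $\xi^*$ is a global minimizer, and (b) holds.

On the closure of the orbit, the directions of the vectors $\zeta_i-\zeta_j$ form finitely many $C^1$ curves together with their limit points. This is a null subset of the unit sphere. Since \eqref{flow} commutes with rotations, almost every rotation of $\xi$ satisfies (c). Condition (a) is vacuous. By Fubini's theorem, almost every $\xi$ is admissible with $\xi^*$ a global minimizer.

For such $\xi$, the limit $\xi^\infty$ in Theorem \ref{main} is also a global minimizer. Thus $|h_i-h_j|=(3t)^{1/3}d_0(1+o(1))$, as asserted.\qed

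\end{document}
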